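# Learning on Hamming Schemes beyond Fourier Sparsity: DNF Formulas and Low-Level Functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study query algorithms for learning functions on the $q$-ary Hamming scheme $C_q^N$. Bohnenblust–Hille inequalities for bounded functions of level $d$, and Mansour's theorem for DNF formulas of width $d$, concentrate the spectrum on $d^{O(d)}$ characters and lead to algorithms with that running time. We give faster algorithms which do not rely on concentration of the global spectrum. Decision lists of width $w$ can be learned agnostically, with error $\varepsilon$, in time $C^{w+1/\varepsilon}N^{C}$, where $C$ depends only on $q$. In particular, for fixed $\varepsilon$, DNF formulas are agnostically learnable in polynomial time with membership queries under the uniform distribution. This answers a question of Gopalan, Kalai and Klivans. For fixed accuracy, bounded functions of level at most $d$, or of total influence at most $d$, can be learned in time $(\log d)^{O(d)}N^{O(1)}$. Both algorithms split the coordinates into random blocks and reconstruct a function one block at a time.

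## 1. Introduction, preliminaries and main results

The standard way to learn a function on a product group is to show that its spectrum is concentrated on few characters and then to find them. Eskenazis and Ivanisvili [EI] observed that Bohnenblust–Hille inequalities supply the required concentration for bounded polynomials on the Boolean cube. Defant, Galicer, Mansilla, Mastyło and Muro [DGMMM, §2.4] extended this to low-level functions on Hamming schemes.

The Bohnenblust–Hille constants are now known to grow polynomially [PT, Iv, STV, SV, BNPR]. For fixed accuracy, a bounded function of level $d$ is therefore concentrated on $d^{O(d)}$ characters. The same count appears for Boolean functions of total influence $d$ [KKLMS] and for DNF formulas of width $d$ [Ma]. In these three settings, the bound $C^d$ would follow, respectively, from bounded Bohnenblust–Hille constants, from the Fourier entropy–influence conjecture, and from Mansour's conjecture. All three questions appear to be open; see [PS] for the last two.

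A principal motivation for Mansour's conjecture is algorithmic. Jackson [Ja] learns DNF formulas in polynomial time when the queried function is itself such a formula. In the agnostic problem the queried function is arbitrary, and one must compete with the best formula. For formulas of polynomial size and fixed accuracy, Gopalan, Kalai and Klivans [GKK1] achieved time $N^{O(\log\log N)}$. They asked whether polynomial time is possible [GKK2], which Mansour's conjecture would imply. We prove that it is, unconditionally.

We first fix the notation.

### 1.1. Fourier analysis on the Hamming scheme

Let $C_q$ be the group of $q$-th roots of unity. Expectations, inner products and norms on $C_q^N$ refer to the uniform probability measure. Every function has an expansion
$$f=\sum_{\alpha\in\mathbb Z_q^N}\widehat f(\alpha)\chi_\alpha,\qquad \chi_\alpha(x)=x_1^{\alpha_1}\cdots x_N^{\alpha_N}.$$
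Throughout, $|\alpha|$ is the size of the support of $\alpha$. We write $E_i$ for averaging in the $i$-th coordinate and put $\Delta_i=I-E_i$. The noise operator $S_\eta$ resamples each coordinate independently with probability $\eta$, so that $S_\eta\chi_\alpha=(1-\eta)^{|\alpha|}\chi_\alpha$.

Logarithms are natural. Unless stated otherwise, $C$ denotes a constant depending only on $q$, whose value may change from line to line.

### Low-level functions and total influence

A function has *level at most $d$* if $\widehat f(\alpha)=0$ whenever $|\alpha|>d$. Its *total influence* is
$$\mathrm I(f)=\sum_{i=1}^N\|\Delta_if\|_1 .$$
For $\pm1$-valued functions on the Boolean cube this is the usual notion.

### Decision lists and DNF formulas

A *subcube of codimension $k$* is obtained by prescribing $k$ coordinates. A *decision list of width $w$* is a finite sequence of rules $(Q_i,\sigma_i)$. Each $Q_i$ is a subcube of codimension at most $w$, each $\sigma_i$ is a sign, and the last subcube is the whole space. The value of the list at $x$ is $\sigma_i$, where $i$ is the first index with $x\in Q_i$. We denote the class of these functions by $\mathcal D_w(C_q^N)$. For $q=2$ it contains all DNF and CNF formulas of width $w$.

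### Learning from queries

An algorithm has *query access* to $h$ if it can request $h(x)$ at points of its choice. Our algorithms are *nonadaptive*: all query points are chosen before any answer is seen. The output is a *hypothesis*, that is, a program which computes a function without further access to $h$. A time bound applies both to constructing the hypothesis and to evaluating it at a point. Arithmetic operations have unit cost.

### Main results

Our main result, Theorem 3.1, concerns an arbitrary function $h:C_q^N\to[-1,1]$. In time $C^{w+1/\varepsilon}N^C$ we construct a random hypothesis $g:C_q^N\to[-1,1]$ with
$$\mathbb E\langle h,g\rangle\ \ge\ \max_{f\in\mathcal D_w(C_q^N)}\langle h,f\rangle-\varepsilon .$$
Exponential dependence on $w$ is necessary, since $\mathcal D_w$ contains every $\pm1$-valued function of $w$ coordinates.

For DNF formulas with $s$ terms the running time is polynomial in $N$, $s$ and $2^{1/\varepsilon}$ (Corollary 3.2). The exponent of $s$ is thus independent of $\varepsilon$. The bound obtained from Mansour's conjecture is $s^{O(\log(1/\varepsilon))}$.

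Theorem 4.1 treats the class studied in [EI, DGMMM]. For fixed $q$ and fixed accuracy, a bounded function of level at most $d$ can be learned from queries in time
$$(\log d)^{O(d)}N^{O(1)} .$$
The same holds for bounded functions of total influence at most $d$. Fourier concentration, combined with a search for the large coefficients [KM], gives $d^{O(d)}N^{O(1)}$.

The two proofs share one idea. Split the coordinates at random into about $d/\log d$ blocks. When all blocks but one are fixed, the remaining function has width or level about $\log d$, and is much easier to learn. If about $\operatorname{poly}(d)$ points suffice in each block, then the product of these sets has only $e^{O(d)}$ points, up to a factor depending on $N$.

Two further ingredients are needed. For agnostic learning, we solve a convex problem on the whole space by an iteration whose values on the product grid can be computed without leaving that grid. For low-level functions, we prevent errors from accumulating over the blocks by summing the error over all possible budgets.

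Reconstruction one block at a time is familiar from tensor-product codes. The allocation of budgets resembles sparse grids [Sm] and multilevel Monte Carlo methods [Gi]. Other borrowed ideas are credited where they are used.

We do not prove any of the three conjectures above, and our algorithms need chosen queries rather than random examples.

## 2. Lines and Fourier weights

For $J\subset[N]$, a *$J$-line* of a function on $C_q^N$ is the function on $C_q^J$ obtained by fixing all coordinates outside $J$. A *random partition into $L$ blocks* places each coordinate independently and uniformly in one of $J_1,\dots,J_L$.

The number of points read in one block will be raised to the power $L$. A factor $\log(2N)$ in this number is harmless, because
$$(\log 2N)^L\le L!\cdot 2N. \tag{2.1}$$

The following lemma locates the relevant coordinates of a line at that cost. Estimates of this type go back to the search for large Fourier coefficients [KM]. For $r:C_q^J\to[-1,1]$, $0<\eta\le\frac12$ and $A\subset J$, put
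$$W_\eta(r,A)=\sum_{\operatorname{supp}\alpha\supset A}\eta^{|A|}(1-\eta)^{|\alpha|-|A|}\,|\widehat r(\alpha)|^2 .$$

**Lemma 2.1.** *The weights $W_\eta(r,A)$ decrease as $A$ grows, and their sum over all $A$ is at most $1$. Let $k\ge0$ and $0<\tau,\zeta<1$. There is a random set of at most*
$$C\tau^{-2}\big(k\log(2N)+\log(2/\zeta)\big)$$
*points, whose law does not depend on $r$, with the following property. From the values of $r$ on this set, any $W_\eta(r,A)$ with $|A|\le k$ can be estimated by an empirical average. With probability at least $1-\zeta$, all these estimates have error at most $\tau$.*

*Proof.* Monotonicity follows from $\eta\le1-\eta$. By the binomial formula, the sum of the weights is $\|r\|_2^2$.

Choose $x$ uniformly. Let $R$ contain each coordinate independently with probability $\eta$, and obtain $x'$ by resampling $x$ on $R$. Then
$$\mathbb E[r(x)r(x')\mid R]=\sum_{\operatorname{supp}\alpha\cap R=\varnothing}|\widehat r(\alpha)|^2 .$$
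Put $s_i=-1$ for $i\in R$ and $s_i=\eta/(1-\eta)$ otherwise. Since $\mathbb Es_i=0$ and $\mathbb E[s_i\mathbf 1_{i\notin R}]=\eta$,
$$\mathbb E\Big[r(x)r(x')\prod_{i\in A}s_i\Big]=W_\eta(r,A).$$
The integrand has modulus at most $1$. Apply Hoeffding's inequality and a union bound over at most $(2N)^k$ sets. ∎

## 3. Agnostic learning of decision lists

The goal of this section is the following theorem.

**Theorem 3.1.** *For every $q\ge2$ there are a constant $C=C(q)$ and a randomized algorithm with the following property. Let $N,w\ge1$ and $0<\varepsilon<1$, and let $h:C_q^N\to[-1,1]$ be arbitrary. Using nonadaptive queries to $h$, in time $C^{w+1/\varepsilon}N^C$, the algorithm constructs a hypothesis $g:C_q^N\to[-1,1]$ such that*
$$\mathbb E\langle h,g\rangle\ge\max_{f\in\mathcal D_w(C_q^N)}\langle h,f\rangle-\varepsilon .$$

**Corollary 3.2.** *Let $h:\{-1,1\}^N\to\{-1,1\}$ be arbitrary, and let $\mathrm{opt}$ be the minimum of $\mathbb P(h\ne f)$ over DNF formulas $f$ with at most $s$ terms. From nonadaptive queries to $h$, in time polynomial in $N$, $s$ and $2^{1/\varepsilon}$, one can construct a Boolean hypothesis $g$ such that*
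$$\mathbb P(h\ne g)\le\mathrm{opt}+\varepsilon$$
*with probability at least $9/10$.*

The proof has three steps. We show that a decision list is very simple on a typical line. We then optimize linear functionals over these simple functions. Finally, we combine the blocks.

Increasing $w$ only enlarges the class. We may therefore assume that $w\ge\max\{w_0,1/\varepsilon\}$, with $w_0=w_0(q)$ large, and aim for time $C^wN^C$. Fix
$$\delta=w^{-7},\qquad t=\lceil\sqrt w\,\rceil,\qquad k=\Big\lfloor\frac{\log w}{4\log(32q)}\Big\rfloor,\qquad L=\Big\lceil(32q)^{64}\,\frac{ew}{k}\Big\rceil .$$
Choose $w_0\ge121$ so that $k\ge1$, $tk\le w$ and $L\le w$. Note that
$$L\log w\le Cw. \tag{3.1}$$
Let $\mathcal H_J$ be the set of functions on $C_q^J$ computed by decision lists of width $k$ with at most $t+1$ rules. It is invariant under change of sign and contains the constants $\pm1$.

### 3.1. Decision lists on a random line

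The next lemma is the compression estimate of Lovett, Wu and Zhang [LWZ], adapted to $q$ letters. We follow their encoding argument and use Shearer's inequality where they use hypercontractivity.

**Lemma 3.3.** *Consider a decision list of width $k$. Let $p_i$ be the probability that $Q_i$ is the first subcube containing a uniform point. For $0<\beta<1$,*
$$\sum_ip_i^\beta\le(q/\beta)^k .$$

*Proof.* Let $A_i$ be the set of points whose first rule is $i$. Choose $B$ by including each coordinate independently with probability $\beta$, and choose $y\in C_q^B$ uniformly. Call $i$ *alive* if $y$ extends to a point of $A_i$.

Suppose that $p_i>0$, and let $X$ be uniform on $A_i$. Given $B$, the probability that $i$ is alive is at least $q^{-|B|}e^{H(X_B)}$, where $H$ is Shannon entropy. Shearer's inequality gives $\mathbb E_BH(X_B)\ge\beta H(X)$. By Jensen's inequality,
$$\mathbb P(i\text{ is alive})\ge p_i^\beta .$$

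Now suppose that $i$ is alive for $(B,y)$. Let $E$ be the set of coordinates prescribed by $Q_i$ that are not in $B$. Extend $(B,y)$ to $(B',y')$ by giving these coordinates their prescribed values.

The subcube defined by $(B',y')$ is contained in $Q_i$ and meets $A_i$. Hence $Q_i$ is the first subcube in the list that contains it. Thus $(B',y')$ determines $i$, and together with $E$ it determines $(B,y)$. Moreover,
$$\mathbb P(B,y)=\mathbb P(B',y')\Big(\frac{q(1-\beta)}{\beta}\Big)^{|E|}.$$
Summing over $(B',y')$ and over subsets $E$ of a set of size at most $k$, we get
$$\sum_i\mathbb P(i\text{ is alive})\le\Big(1+\frac{q(1-\beta)}\beta\Big)^k\le(q/\beta)^k .\qquad∎$$

**Lemma 3.4.** *Let $f\in\mathcal D_w(C_q^N)$, and let $J$ contain each coordinate independently with probability $1/L$. There is a function $f_J$, all of whose $J$-lines belong to $\mathcal H_J$, such that*
$$\mathbb E_J\|f-f_J\|_1\le\delta .$$

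*Proof.* Delete all rules which prescribe more than $k$ coordinates of $J$. The value at $x$ can change only if its first rule is deleted. For fixed $x$, this has probability at most
$$\binom wkL^{-k}\le\Big(\frac{ew}{kL}\Big)^k\le(32q)^{-64k}\le w^{-8}.$$

Every $J$-line of the remaining function is a decision list of width $k$. Apply Lemma 3.3 to it with $\beta=1/32$. This gives $\sum p_i^\beta\le S$, where $S=w^{1/4}$.

On each line, keep the $t$ rules with the largest $p_i$ and the last rule. Every deleted rule has $p_i^\beta\le S/t$. The proportion of points at which the line changes is therefore at most
$$S\,(S/t)^{(1-\beta)/\beta}=S^{32}t^{-31}\le w^{-15/2}.$$
The resulting function $f_J$ satisfies $\mathbb E_J\|f-f_J\|_1\le4w^{-15/2}\le\delta$. ∎

### 3.2. Linear optimization on lines

We may spend time $C^w$ on a line, but we may read only few of its values. Selecting coordinates by their noisy influence is a standard device in junta testing.

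**Lemma 3.5.** *There is a randomized procedure which, given $r:C_q^J\to[-1,1]$, returns $v\in\mathcal H_J$ with*
$$\mathbb E\langle r,v\rangle\ge\max_{v^*\in\mathcal H_J}\langle r,v^*\rangle-\delta .$$
*It runs in time $C^wN^C$. It reads $r$ on a random set of at most $w^C\log(2N)$ points, whose law does not depend on $r$.*

*Proof.* Put $\eta=\delta/(20w)$ and $\tau=\eta\delta^2/(100w)$. By Lemma 2.1, estimate all the weights $W_\eta(r,\{i\})$ within $\tau$, with failure probability at most $\delta/10$. Let $V$ consist of the coordinates whose estimate is at least $2\tau$. If the estimates succeed, then $|V|\le1/\tau$ and
$$\|\Delta_iS_\eta r\|_2^2\le\eta^{-1}W_\eta(r,\{i\})\le3\tau/\eta\qquad(i\notin V).$$
If $|V|>1/\tau$, return a constant.

Let $v^*\in\mathcal H_J$ be optimal. It depends on a set $K$ of at most $tk\le w$ coordinates. Let $v'$ be its average over the coordinates outside $V$. Then $v'$ is a convex combination of members of $\mathcal H_J$ which depend only on $V$.

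The function $z=v^*-v'$ depends only on $K$ and satisfies $|z|\le2$. Hence $\|z-S_\eta z\|_1\le4\eta w$. Also $\|z\|_2\le1$, and the support of every frequency of $z$ meets $K\setminus V$. Consequently,
$$|\langle r,z\rangle|\le4\eta w+\Big(\sum_{i\in K\setminus V}\|\Delta_iS_\eta r\|_2^2\Big)^{1/2}\le\frac{2\delta}5 .$$

The number of members of $\mathcal H_J$ which depend only on $V$ is at most
$$\big(2(q|V|+1)^k\big)^{t+1}\le e^{C\sqrt w\log^2w}.$$
An independent uniform sample of size $w^C$ estimates all their correlations with $r$ within $\delta/10$, with failure probability at most $\delta/10$. Search through these members and return one with the largest estimate.

If both samples succeed, the loss is at most $3\delta/5$. The failure events contribute at most $2\delta/5$ to the expected loss. ∎

### 3.3. Proof of Theorem 3.1

Choose a random partition $J_1,\dots,J_L$. Let $\mathcal C_j$ be the closed convex set of functions on $C_q^N$ all of whose $J_j$-lines lie in the convex hull of $\mathcal H_{J_j}$.

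For $r:C_q^N\to[-1,1]$, define $O_j(r)$ by applying Lemma 3.5 to every $J_j$-line of $r$. We use **the same sample points for all these lines**, and a fresh sample for every application of $O_j$. Linearity of expectation gives, conditionally on all earlier choices,
$$O_j(r)\in\mathcal C_j,\qquad\mathbb E\langle r,O_j(r)\rangle\ge\max_{v\in\mathcal C_j}\langle r,v\rangle-\delta. \tag{3.2}$$

We first define the construction on the whole space. Its cost is examined in the last step. Put $B=w^4$ and $R=\delta^{-2}$. Let $f\in\mathcal D_w(C_q^N)$ maximize $\langle h,f\rangle$, and note that $\langle h,f\rangle\ge0$.

**Step 1: a function which is simple in every direction.** We use projected gradient ascent on Lagrange multipliers, with the regret estimate of [Zi].

Start with $\lambda_{j,1}=0$ for all $j$. For $n=1,\dots,R$, set
$$u_n=\operatorname{sign}\Big(h-\sum_j\lambda_{j,n}\Big),\qquad v_{j,n}=O_j(\lambda_{j,n}/B),$$
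where $\operatorname{sign}0=1$. Let $\lambda_{j,n+1}$ be the pointwise truncation to $[-B,B]$ of
$$\lambda_{j,n}+\gamma\,(u_n-v_{j,n}),\qquad\gamma=\frac{B}{2\sqrt R}.$$
Finally, put
$$u=\frac1R\sum_nu_n,\qquad v_j=\frac1R\sum_nv_{j,n}\in\mathcal C_j .$$

By the choice of $u_n$,
$$\Big\langle h-\sum_j\lambda_{j,n},\,u_n\Big\rangle\ge\Big\langle h-\sum_j\lambda_{j,n},\,f\Big\rangle .$$
By (3.2) and Lemma 3.4,
$$\mathbb E\langle\lambda_{j,n},v_{j,n}\rangle\ge\mathbb E\langle\lambda_{j,n},f_{J_j}\rangle-B\delta\ge\mathbb E\langle\lambda_{j,n},f\rangle-2B\delta .$$
Adding these inequalities gives
$$\mathbb E\Big[\langle h,u_n\rangle-\sum_j\langle\lambda_{j,n},u_n-v_{j,n}\rangle\Big]\ge\langle h,f\rangle-2LB\delta. \tag{3.3}$$

Fix $j$ and a point of $C_q^N$. Write $\lambda_n$ and $\xi_n$ for the values of $\lambda_{j,n}$ and $u_n-v_{j,n}$ at that point. For $|\lambda|\le B$,
$$(\lambda_{n+1}-\lambda)^2\le(\lambda_n-\lambda)^2+2\gamma(\lambda_n-\lambda)\xi_n+4\gamma^2 .$$
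Sum over $n$ and choose $\lambda=B\operatorname{sign}\sum_n\xi_n$. This yields
$$\frac1R\sum_n\lambda_n\xi_n\ge B\Big|\frac1R\sum_n\xi_n\Big|-\frac{2B}{\sqrt R}.$$
Averaging (3.3) over $n$, we therefore obtain
$$\mathbb E\Big[\langle h,u\rangle-B\sum_j\|u-v_j\|_1\Big]\ge\langle h,f\rangle-4LB\delta\ge\langle h,f\rangle-4w^{-2}. \tag{3.4}$$

Since $\langle h,u\rangle\le1$, it follows that $\sum_j\mathbb E\|u-v_j\|_1\le2/B$. Using $|u-v_j|\le2$ and the Cauchy–Schwarz inequality, we get
$$\sum_j\mathbb E\|u-v_j\|_2\le2\sqrt{L/B}\le2w^{-3/2}. \tag{3.5}$$

**Step 2: reconstruction one block at a time.** Let $P_j$ be the nearest-point projection onto $\mathcal C_j$ in $L_2$. We approximate it by the Frank–Wolfe method [FW].

Given $a:C_q^N\to[-1,1]$, start with $p_0=0\in\mathcal C_j$ and set
$$p_{n+1}=(1-\delta)p_n+\delta\,O_j\big((a-p_n)/2\big).$$
Write $p^*=P_ja$ and
$$e_n=\mathbb E\|a-p_n\|_2^2-\|a-p^*\|_2^2 .$$
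We have
$$2\langle a-p_n,p^*-p_n\rangle\ge\|a-p_n\|_2^2-\|a-p^*\|_2^2 .$$
Expanding the square and applying (3.2) thus gives $e_{n+1}\le(1-\delta)e_n+8\delta^2$. Since $e_0\le1$, we get $e_R\le9\delta$. The Pythagorean inequality for projections onto convex sets then yields
$$\mathbb E\|p_R-P_ja\|_2^2\le9\delta. \tag{3.6}$$

Put $g_0=u$. For $j=1,\dots,L$, let $g_j$ be the output $p_R$ of this procedure for the block $J_j$ and the input $a=g_{j-1}$. The hypothesis is $g=g_L$.

The map $P_j$ is $1$-Lipschitz and fixes $v_j$. Hence (3.6) gives
$$\mathbb E\|g_j-u\|_2\le\mathbb E\|g_{j-1}-u\|_2+2\,\mathbb E\|u-v_j\|_2+3\sqrt\delta .$$
By (3.5), $\mathbb E\|g-u\|_2\le4w^{-3/2}+3w^{-5/2}$. Together with (3.4), this proves
$$\mathbb E\langle h,g\rangle\ge\langle h,f\rangle-11w^{-3/2}\ge\langle h,f\rangle-\varepsilon .$$

**Step 3: computation on a grid.** Let $X_j\subset C_q^{J_j}$ be the union of the sample sets used in the $2R$ applications of $O_j$. These sets can be drawn in advance. Put
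$$X=X_1\times\cdots\times X_L .$$
By Lemma 3.5, (2.1) and (3.1),
$$|X|\le\big(w^C\log2N\big)^L\le C^wN .$$

The algorithm queries $h$ on $X$. To compute $O_j(r)$ at a point of $X$, one needs $r$ only at points obtained by replacing its $j$-th block with an element of $X_j$. These points again belong to $X$. Consequently, all the functions in Step 1 can be tabulated on $X$, round by round, with at most $RL|X|$ calls to the procedure of Lemma 3.5. The algorithm stores the table of $u$ on $X$ and the samples of Step 2.

To evaluate $g$ at $x=(x_1,\dots,x_L)$, compute successively the tables of $g_j$ on
$$\{x_1\}\times\cdots\times\{x_j\}\times X_{j+1}\times\cdots\times X_L,\qquad j=0,1,\dots,L .$$
The first table is the stored one. Each table determines the next: an entire $J_j$-line of $g_j$ is obtained, as an explicit convex combination of decision lists, from the values of $g_{j-1}$ on that line at the points of $X_j$.

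This takes at most $RL|X|$ further calls and no access to $h$. Both time bounds are therefore $C^wN^C$. ∎

*Proof of Corollary 3.2.* Put $\varepsilon'=\varepsilon/4$. Deleting the terms of width greater than $w=\lceil\log_2(s/\varepsilon')\rceil$ changes a formula on a set of measure at most $\varepsilon'$.

Apply Theorem 3.1 with this $w$ and accuracy $\varepsilon'$. Replace the output $g$ by $\operatorname{sign}(g-\theta)$, where $\theta$ is uniform on $[-1,1]$. This preserves the expected correlation with $h$.

Correlations are at most $1$, and the optimal correlation over $\mathcal D_w$ is nonnegative. Hence, with probability at least $\varepsilon'/3$, the resulting correlation is within $2\varepsilon'$ of that optimum.

Repeat $O(1/\varepsilon)$ times. Estimate all the resulting correlations within $\varepsilon'$ on an independent uniform sample, and select the best hypothesis. With probability at least $9/10$, its correlation is within $4\varepsilon'$ of the optimum over $\mathcal D_w$. Since $\mathbb P(h\ne g)=(1-\langle h,g\rangle)/2$, its error is at most $\mathrm{opt}+3\varepsilon'$. ∎

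**Remark 3.6.** The constants, including the degree of the polynomial in Corollary 3.2, are very large. We have not tried to optimize them.

## 4. Learning low-level functions

For decision lists, the error on one line was small enough to be summed over all blocks. No such approximation is available for a general bounded function of low level. We use a different reconstruction, which needs only an average bound on the complexity of the lines.

**Theorem 4.1.** *For $q\ge2$ and $0<\varepsilon<1$ there is a constant $C=C(q,\varepsilon)$ with the following property. Let $d\ge3$, and consider either of the classes of functions $f:C_q^N\to[-1,1]$ defined by:*

1. *$f$ has level at most $d$;*
2. *$\mathrm I(f)\le d$.*

*For each class there is a randomized algorithm which, using nonadaptive queries to $f$, constructs in time $(\log d)^{Cd}N^C$ a hypothesis $g$ with*
$$\mathbb E\|f-g\|_2^2\le\varepsilon .$$

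Complex-valued functions are handled by separating real and imaginary parts.

### 4.1. Fourier entropy of the lines

Let $\varphi(s)=s\log(1+1/s)$, with $\varphi(0)=0$. This function is increasing and satisfies $s\log(1/s)\le\varphi(s)\le\sqrt s$. We shall work with functions $F:C_q^N\to[-1,1]$ such that, for some $D\ge16$,
$$\sum_\alpha|\alpha|^2|\widehat F(\alpha)|^2\le D^2,\qquad\sum_i\mathbb E\,\varphi\big(|\Delta_iF|^2\big)\le2qD. \tag{4.1}$$
The first condition implies $\sum_i\|\Delta_iF\|_2^2\le D$.

To verify the second condition for low-level functions, we use the commutator argument by which Aaronson, Ben-David, Kothari, Rao and Tal [ABKRT] compare spectral sensitivity with degree.

**Lemma 4.2.** *If $f:C_q^N\to[-1,1]$ has level at most $d$, then*
$$\sum_i\mathbb E\,\varphi(|\Delta_if|^2)\le2qd .$$

*Proof.* Let $\Lambda=\sum_i\Delta_i$, so that $\Lambda\chi_\alpha=|\alpha|\chi_\alpha$. Let $M_f$ be multiplication by $f$. It changes levels by at most $d$.

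For a unit vector $\psi$, the function
$$s\mapsto\langle e^{is\Lambda}M_fe^{-is\Lambda}\psi,\psi\rangle$$
is therefore a trigonometric polynomial of degree at most $d$, bounded by $1$. Bernstein's inequality gives $|\langle[\Lambda,M_f]\psi,\psi\rangle|\le d$.

Let $x^i$ be obtained from $x$ by resampling its $i$-th coordinate, and put $Y_i=f(x)-f(x^i)$. Take $\psi=e^{i\theta f}$ with $\theta$ real. Since $Y_i$ has a symmetric law, the last inequality becomes
$$\Big|\sum_i\mathbb E\,Y_i\sin(\theta Y_i)\Big|\le d .$$
Integration against $e^{-\eta\theta}\,d\theta$ on $(0,\infty)$ gives
$$\sum_i\mathbb E\frac{Y_i^2}{\eta^2+Y_i^2}\le\frac d\eta .$$
Multiply by $2\eta$ and integrate over $0<\eta<1$. This yields $\sum_i\mathbb E\varphi(Y_i^2)\le2d$.

Finally, $|\Delta_if(x)|$ is at most the largest of the $q$ possible values of $|Y_i|$ given $x$. Hence $\mathbb E\varphi(|\Delta_if|^2)\le q\,\mathbb E\varphi(Y_i^2)$. ∎

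For a function $G$ with $\|G\|_2\le1$, define
$$\mathsf H(G)=\sum_\alpha|\widehat G(\alpha)|^2\log\frac1{|\widehat G(\alpha)|^2}.$$
Let $\mathsf H_\rho(F)$ be the expectation of $\mathsf H(G)$ for a uniformly chosen $J$-line $G$ of $F$, where $J$ contains each coordinate independently with probability $\rho$.

The next estimate is an entropy form of the halving arguments behind the $d^{O(d)}$ bounds; compare [KKLMS, PT]. We shall apply it with $\rho D$ of order $\log D$.

**Lemma 4.3.** *If $F$ satisfies (4.1) and $\rho D\ge1$, then*
$$\mathsf H_\rho(F)\le C\rho D\log(2\rho D).$$

*Proof.* The logarithmic Sobolev inequality for the complete graph [DS] and its tensorization give, for every complex function $g$ on a power of $C_q$,
$$\|g\|_2^2\log\frac1{\|g\|_2^2}\le\mathbb E\,|g|^2\log\frac1{|g|^2}+C\sum_i\|\Delta_ig\|_2^2. \tag{4.2}$$

Let $G$ be a $J$-line, and split $J=J_1\sqcup J_2$ at random. The array $|\widehat G|^2$ has total mass at most $1$. By subadditivity of entropy, $\mathsf H(G)$ is at most the sum of the corresponding expressions for its two marginals.

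The first marginal at $\alpha$ is $\|g_\alpha\|_2^2$, where $g_\alpha(y)$ is the $\alpha$-th Fourier coefficient of $G(\cdot,y)$. Apply (4.2) to each $g_\alpha$, and argue symmetrically for the second marginal. Taking expectations gives
$$\mathsf H_\rho(F)\le2\,\mathsf H_{\rho/2}(F)+C\rho D. \tag{4.3}$$

For a second estimate, change the mass of $|\widehat G|^2$ at $\alpha=0$ to obtain a probability distribution. Its $i$-th coordinate is nonzero with probability $I_i=\|\Delta_iG\|_2^2$. Subadditivity over single coordinates gives
$$\mathsf H(G)\le1+\sum_{i\in J}I_i\log\frac{eq}{I_i}.$$
By (4.2), applied to $\Delta_iG$,
$$I_i\log\frac1{I_i}\le\mathbb E\varphi(|\Delta_iG|^2)+C\sum_{j\in J}\|\Delta_j\Delta_iG\|_2^2 .$$
Averaging and using (4.1), we obtain
$$\mathsf H_\rho(F)\le1+C(\rho D+\rho^2D^2). \tag{4.4}$$

Iterate (4.3) until $1\le\rho D<2$, and then apply (4.4). ∎

### 4.2. Reconstructing a line from approximations of different quality

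Think of $U_a$ as an approximation to $G$ which costs $e^{4a}$ to evaluate. Within a budget $e^{4T}$ we can read a few values of the expensive approximations and many values of the cheap ones.

The essential feature of the next lemma is that the previous errors occur with a coefficient arbitrarily close to $1$.

**Lemma 4.4.** *Let $M\ge1$ be an integer, let $0<\delta\le\frac12$, and let $J\subset[N]$. There are random sets $Y_0,\dots,Y_M\subset C_q^J$ with*
$$|Y_b|\le Qe^{4b},\qquad Q=C\big((M+1)/\delta\big)^3\log(2N),$$
*and a procedure with the following properties.*

*Given $U_0,\dots,U_M:C_q^J\to[-1,1]$, it produces $U_0',\dots,U_M':C_q^J\to[-1,1]$. The function $U'_T$ is computed, in time polynomial in $N$, $Q$ and $e^M$, from the values of $U_a$ on $Y_b$ for $a+b\le T$. For every $G:C_q^J\to[-1,1]$,*
$$\begin{aligned}
\sum_{T=0}^M\mathbb E\|G-U'_T\|_2^2\le{}&\Big(\frac{1+\delta}{1-\delta}\Big)^2\Big[\sum_{a=0}^M\|G-U_a\|_2^2+\mathsf H(G)\\
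&\qquad+\log(2q)\sum_\alpha|\alpha||\widehat G(\alpha)|^2+\log\frac e\delta\Big]+9\delta(M+1).
\end{aligned}$$

*Proof.* Put $\tau_b(\alpha)=(2q)^{|\alpha|}e^{-b}$.

**Finding the frequencies.** For $0\le a,b\le M$ we construct a list $\mathcal L_{a,b}$ such that
$$|\mathcal L_{a,b}|\le4e^{3b},\qquad\alpha\notin\mathcal L_{a,b}\ \Longrightarrow\ |\widehat{U_a}(\alpha)|<\tau_b(\alpha). \tag{4.5}$$

If $|\widehat{U_a}(\alpha)|\ge\tau_b(\alpha)$, then $(2q)^{|\alpha|}\le e^b$. Moreover, $W_{1/2}(U_a,A)\ge e^{-2b}$ for every $A\subset\operatorname{supp}\alpha$.

Use Lemma 2.1 to estimate the weights of sets of size at most $b$ within $e^{-2b}/4$. Starting with the empty set and adding one coordinate at a time, retain the sets $A$ which satisfy $(2q)^{|A|}\le e^b$ and have estimated weight at least $e^{-2b}/2$.

If the estimates succeed, at most $4e^{2b}$ sets are retained. We stop the search if this number is exceeded. The frequencies whose supports are retained sets form a list satisfying (4.5).

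A uniform sample also estimates all coefficients $\widehat{U_a}(\alpha)$ with $|\alpha|\le b$ within
$$\frac{\delta e^{-2b}}{3\sqrt{M+1}}. \tag{4.6}$$
Let $Y_b$ be the union of the two samples. By Hoeffding's inequality, the stated size suffices for all the estimates, for all $a$ and $b$, to succeed with probability at least $1-\delta$. We work on this event until the last paragraph.

**The reconstruction rule.** Define
$$b_T(\alpha)=\min\{b:\ \alpha\in\mathcal L_{a,b}\text{ for some }0\le a\le T-b\},$$
with $\min\varnothing=\infty$. This is a nonincreasing function of $T$.

Let $V_T$ have coefficient $\widehat{U_{T-b}}(\alpha)$ when $b=b_T(\alpha)$ is finite, and coefficient zero otherwise. The procedure replaces these coefficients by their estimates from $Y_b$, takes the real part, and truncates to $[-1,1]$. The result is $U_T'$.

At most $4(M+1)e^{3b}$ frequencies have $b_T(\alpha)=b$. By (4.6), the estimation changes $V_T$ by at most $\delta$ in $L_2$. Since also $\|G-U_T'\|_2\le2$, we obtain
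$$\|G-U'_T\|_2^2\le\|G-V_T\|_2^2+5\delta. \tag{4.7}$$

**Summing over the budgets.** Fix $\alpha$. Write $\theta=\widehat G(\alpha)$ and $\theta_a=\widehat{U_a}(\alpha)$, with $\theta_a=0$ for $a<0$.

Suppose first that $\theta\neq0$. Let $b^*$ be the least nonnegative integer with $\tau_{b^*}(\alpha)\le\delta|\theta|$, and put
$$a(T)=T-\min\{b_T(\alpha),b^*\}.$$
The map $T\mapsto a(T)$ is **strictly increasing**, with values in $[-b^*,M]$.

If $b_T(\alpha)\le b^*$, then $\widehat{V_T}(\alpha)=\theta_{a(T)}$. Otherwise, (4.5) gives $|\theta_a|\le\delta|\theta|$ for every $a\le T-b^*$. In that case both $\widehat{V_T}(\alpha)$ and $\theta_{a(T)}$ have modulus at most $\delta|\theta|$. In either case,
$$|\theta-\widehat{V_T}(\alpha)|\le\frac{1+\delta}{1-\delta}\,|\theta-\theta_{a(T)}| .$$
Each index $a$ is used at most once. Therefore
$$\sum_{T=0}^M|\theta-\widehat{V_T}(\alpha)|^2\le\Big(\frac{1+\delta}{1-\delta}\Big)^2\Big(b^*|\theta|^2+\sum_{a=0}^M|\theta-\theta_a|^2\Big). \tag{4.8}$$

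If $\theta=0$, only the budgets with $b_T(\alpha)<\infty$ contribute. On these budgets $T-b_T(\alpha)$ is strictly increasing, so (4.8) holds without its first term.

Finally,
$$b^*\le\log\frac1{|\theta|}+|\alpha|\log(2q)+\log\frac e\delta .$$
Sum (4.8) over $\alpha$ and apply (4.7). The failure event adds at most $4\delta$ for each $T$. ∎

### 4.3. Proof of Theorem 4.1

We first choose a function $F$ satisfying (4.1), together with an initial approximation $U^0$.

In case 1, take $F=U^0=f$ and $D=\max\{d,16\}$. Lemma 4.2 gives (4.1).

In case 2, put $\eta=\varepsilon/(8d)$, $D=1/\eta$ and $F=S_\eta f$. Since $|\Delta_if|\le2$,
$$\|f-F\|_2^2\le\eta\sum_i\|\Delta_if\|_2^2\le2\eta d=\varepsilon/4 .$$
The first condition in (4.1) follows from $n(1-\eta)^n\le1/\eta$. The second follows from $\varphi(s)\le\sqrt s$ and $\|\Delta_iF\|_1\le\|\Delta_if\|_1$.

In this case $F(x)=\mathbb E_\xi f(x\xi)$, where the coordinates of $\xi$ are independent, equal to $1$ with probability $1-\eta$ and otherwise uniform. Let $U^0$ be the average of $M+1$ independent such translates of $f$, with $M$ as below.

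In both cases set
$$L=\Big\lceil\frac D{\log D}\Big\rceil,\qquad M=\lceil C_1D\log\log D\rceil,\qquad\delta=\frac1{L(M+1)},$$
where $C_1\ge1$ will be chosen in terms of $q$ and $\varepsilon$.

Choose a random partition into $L$ blocks, and put $U_T^0=U^0$ for $0\le T\le M$. Obtain $(U_T^j)_T$ from $(U_T^{j-1})_T$ by applying Lemma 4.4 on every $J_j$-line. The sample sets $Y_b^j$ are common to all these lines and independent of the earlier choices.

Define
$$\mathcal E_j=\sum_{T=0}^M\mathbb E\|F-U_T^j\|_2^2 .$$
Then $\mathcal E_0\le1$. Averaging Lemma 4.4 over the lines and the partition gives
$$\mathcal E_j\le\Big(\frac{1+\delta}{1-\delta}\Big)^2\Big[\mathcal E_{j-1}+\mathsf H_{1/L}(F)+\frac{D\log(2q)}L+\log\frac e\delta\Big]+\frac9L .$$
The product of the $L$ prefactors is bounded by an absolute constant. Since $1\le D/L\le\log D$, Lemma 4.3 yields
$$\mathcal E_L\le C\big(D\log\log D+L\log(e/\delta)\big)\le C(1+\log C_1)\,D\log\log D .$$

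Choose $C_1$ so that $\mathcal E_L\le\varepsilon(M+1)/4$, and let
$$g=\frac1{M+1}\sum_{T=0}^MU_T^L .$$
By convexity, $\mathbb E\|F-g\|_2^2\le\varepsilon/4$. Hence $\mathbb E\|f-g\|_2^2\le\varepsilon$ in both cases.

It remains to bound the cost. Evaluating $U_T^j$ at one point requires at most $Qe^{4b}$ evaluations of $U_a^{j-1}$ for each pair with $a+b\le T$. By induction, it requires at most
$$\big(Q(M+1)^2\big)^je^{4T}$$
evaluations of $U^0$. The number of calls to the line procedure is at most $j$ times this quantity.

When $j=L$, all the points at which $U^0$ is evaluated belong to
$$\bigcup_{b_1+\dots+b_L\le M}Y^1_{b_1}\times\cdots\times Y^L_{b_L}.$$
This set depends neither on $f$ nor on the point at which $g$ is evaluated. The algorithm tabulates $U^0$ on it by nonadaptive queries, and the table defines the hypothesis.

Allow $C$ now to depend on $\varepsilon$ as well. By (2.1),
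$$\big(Q(M+1)^2\big)^L\le\big(D^C\log2N\big)^L\le e^{CD}N .$$
The size of the table and the evaluation time are therefore at most
$$e^{CM}N^C\le(\log d)^{Cd}N^C .\qquad∎$$

We conclude with two remarks.

**Remark 4.5.** A monotone Boolean function of $N$ variables has total influence at most $\sqrt N$. For fixed accuracy, Theorem 4.1 learns such functions from queries in time $(\log N)^{O(\sqrt N)}$. The algorithm of Bshouty and Tamon [BT], which needs only random examples, takes time $N^{O(\sqrt N)}$.

**Remark 4.6.** In case 1, a number of queries exponential in $d$ is necessary [EIS]. We do not know whether the running time in Theorem 4.1 can be reduced to $C^dN^C$. The remaining factor $\log\log d$ in the exponent comes from Lemma 4.3.
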